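\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\ep}{\varepsilon}
\begin{document}
\title{{\bf Dynamical construction of K\"ahler-Einstein metrics on Fano and Calabi-Yau manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We extend Tsuji's dynamical system of Bergman kernels to every polarized manifold $(X,L)$ with $c_1(X)=\lambda c_1(L)$, whatever the sign of $\lambda$. If $c_1(L)$ contains a K\"ahler-Einstein form, the system converges to one in the $C^\infty$ topology, at a polynomial rate, from every continuous initial metric. Otherwise it diverges. Nothing is assumed about the automorphism group, and the metrics need not be moved by automorphisms.
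\end{abstract}
\tableofcontents

\section{Introduction}

Let $L$ be an ample line bundle on a complex projective manifold $X$ of dimension $n\geq1$, and suppose that $c_1(X)=\lambda c_1(L)$ in $H^2(X,\mathbb R)$. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. A K\"ahler form $\omega\in c_1(L)$ is K\"ahler-Einstein if
\[
-dd^c\log\omega^n=\lambda\omega .
\]
Such a form exists when $\lambda\leq0$ (\cite{a,y}). When $\lambda>0$ it may fail to exist, and it is unique only up to automorphisms (\cite{bm}).

For $L=K_X$, Tsuji obtained this form from a single sequence of Bergman kernels. A hermitian metric $h_m$ on $mK_X$ defines an $L^2$ inner product on $H^0(X,(m+1)K_X)$, and $h_{m+1}$ is the inverse of the corresponding Bergman kernel.

\begin{theorem}\label{old}(\cite{ts,sw})
Suppose that $K_X$ is ample. After multiplication by suitable constants, the metrics $h_m^{1/m}$ converge uniformly to the inverse of the K\"ahler-Einstein volume form. $\square$
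\end{theorem}

Tsuji identified the lower limit of the sequence, and Song and Weinkove proved uniform convergence with error $O(m^{-1}\log m)$. Berndtsson \cite{bn2} gave another proof. Following his method, Dang and T\^o \cite{dt} obtained the error $O(m^{-1})$, also on complete manifolds of bounded geometry. These arguments use the negative sign, which makes each step a contraction. In this article we remove the restriction on the sign.

Fix a smooth metric $h$ on $L$ with curvature form $\omega>0$. We denote the induced norms on $mL$ by $|\cdot|$ and put $\omega_u=\omega+dd^cu$. Let $\mu$ be the volume form of mass one with $-dd^c\log\mu=\lambda\omega$. For $u\in C^0(X)$ set
\[
\mu_u=\frac{e^{-\lambda u}\mu}{\int_Xe^{-\lambda u}\mu},\qquad
H_m(u)(s,s)=\int_X|s|^2e^{-mu}\mu_u\quad(s\in H^0(X,mL)).
\]
If $|mL|$ is base point free and $s_1,\dots,s_{N_m}$ is an orthonormal basis for $H_m(u)$, set
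\[
T_mu=\frac1m\log\Big(\frac1{N_m}\sum_i|s_i|^2\Big).
\]
The metric $he^{-T_mu}$ depends only on $he^{-u}$, and $T_m(u+c)=T_mu+c$ for constants $c$. Choose $m_0\geq1$ such that $|mL|$ is base point free for all $m>m_0$. Starting from any $u_{m_0}\in C^0(X)$, define
\begin{equation}\label{system}
u_m=T_mu_{m-1}\qquad(m>m_0).
\end{equation}
For $L=K_X$ the metrics $(he^{-u_m})^m$ are those of Tsuji, up to constant factors.

For a K\"ahler-Einstein form $\omega_E\in c_1(L)$, let $\nu$ be the smallest eigenvalue of $-\mathrm{tr}_{\omega_E}dd^c$ which is larger than $\max(\lambda,0)$. It does not depend on the choice of $\omega_E$. Our main result is the following.

\begin{theorem}\label{main}
Let $\{u_m\}$ be given by (\ref{system}), with $u_{m_0}$ an arbitrary continuous function.
\begin{enumerate}
\item If $c_1(L)$ contains a K\"ahler-Einstein form, then $u_m$ converges in $C^\infty(X)$ to a function $u_\infty$ such that $\omega_{u_\infty}$ is K\"ahler-Einstein. For every $r\geq0$ and every $\gamma<\min(2,\nu-\lambda)$,
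\[
\|u_m-u_\infty\|_{C^r}=O(m^{-\gamma}).
\]
\item Otherwise $\osc u_m=\sup u_m-\inf u_m$ tends to infinity. $\square$
\end{enumerate}
\end{theorem}

The maps $T_m$ are due to Donaldson \cite{do}, who iterates one of them at a fixed level $m$. Its fixed points are called balanced metrics, and K\"ahler-Einstein metrics are then reached by a second limit $m\to\infty$ (\cite{ke,bbgz,io}). Berman \cite{be2} showed that the iteration at a fixed high level approximates the K\"ahler-Ricci flow, and deduced a construction with two indices in the Calabi-Yau case. Takahashi \cite{ta} proved the approximation in the $C^\infty$ topology. For the flow itself, convergence is due to Cao, Perelman and Tian-Zhu (\cite{cao,tz}). In (\ref{system}) there is one index, each level is used once, and the first level does not depend on the initial metric.

\begin{remark}
There is a toric K\"ahler-Einstein Fano manifold on which $T_m$, for $L=-K_X$, has no fixed point for any large $m$ (\cite{sat}). The construction by balanced metrics fails there, while Theorem \ref{main} applies. $\square$
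\end{remark}

The main difficulty is the case $\lambda>0$. The steps may then expand the uniform norm, and the natural Lyapunov function of $T_m$ changes with $m$. In Section 3 we prove that these changes are summable along every orbit. In Section 4 we pass from energy bounds to uniform bounds by an estimate of Alexandrov-Bakelman-Pucci type, which we derive from the functional Santal\'o inequality. The same estimate allows us to linearize the system in Section 5. The proof is completed in Section 6.

We do not treat K\"ahler-Ricci solitons, singular varieties or general metrics of constant scalar curvature, and we do not claim that the exponent is optimal.

\section{Preliminaries}

We write $\|\cdot\|$ for the uniform norm and $\MA(u)=\omega_u^n/\int_X\omega^n$. Levels $k,m$ are always assumed large. Positive constants $C,c$ may change from line to line.

\subsection{Bergman kernels}

Put $\F(u)=-\lambda^{-1}\log\int_Xe^{-\lambda u}\mu$, with $\F(u)=\int_Xu\,\mu$ if $\lambda=0$. The function $\rho_k(u)=e^{k(T_ku-u)}$ has integral one against $\mu_u$. For $\lambda\geq0$, Jensen's inequality gives
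\begin{equation}\label{diss}
\F(u)-\F(T_ku)\geq\frac{e_k(u)}k,\qquad e_k(u):=-\int_X\log\rho_k(u)\,\mu_u\geq0 .
\end{equation}
We shall often use the extremal property
\begin{equation}\label{extremal}
N_ke^{kT_ku(x)}=\sup_{s\neq0}\frac{|s(x)|^2}{H_k(u)(s,s)} .
\end{equation}
Let $S_ku=T_ku+\frac\lambda k\F(u)$. This map is defined in the same way as $T_k$, using the form $\int|s|^2e^{-(k+\lambda)u}\mu$. Orbits of $\{S_k\}$ and of $\{T_k\}$ differ by constants. By the extremal property,
\begin{equation}\label{lip}
\sup(S_ku-S_kv)\leq(1+\lambda/k)\sup(u-v).
\end{equation}

A \emph{bounded family} is a bounded subset of $C^\infty(X)$ on which $\omega_w\geq c\omega$. The Tian-Catlin-Zelditch expansion (\cite{dlm}, \cite[Chapter 4]{mm}) says that for every $A$,
\begin{equation}\label{tyz}
S_kw=w+\sum_{i=0}^Ak^{-1-i}F_i(w)+O(k^{-A-2}),\quad
F_0(w)=\log\frac{\MA(w)}\mu+\lambda w,
\end{equation}
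in every $C^r$ norm, uniformly on bounded families. Each $F_i(w)$ is a smooth function of a finite jet of $w$. If $\omega$ is K\"ahler-Einstein, the second coefficient of the Bergman density is constant. Since $\rho_k(0)$ has mean one, we then have
\begin{equation}\label{ke}
S_k0=O(k^{-3}).
\end{equation}

Let $K_w$ be the reproducing kernel of $\int|s|^2e^{-(k+\lambda)w}\mu$. Let $Q_w$ be the averaging operator given by the probability measures
\[
Q_w(x,dy)=\frac{|K_w(x,y)|^2}{K_w(x,x)}e^{-(k+\lambda)w(y)}\mu(dy).
\]
For continuous $v$ we have
\begin{equation}\label{berezin}
e^{\pm k(S_k(w+v)-S_kw)}\leq Q_w\big(e^{\pm(k+\lambda)v}\big).
\end{equation}
For the minus sign, insert $K_w(\cdot,x)$ in the extremal property. For the plus sign, apply the Cauchy-Schwarz inequality to the reproducing formula.

Let $\Delta_w=\mathrm{tr}_{\omega_w}dd^c$ and $\Delta=\Delta_0$. Let $P_w=\exp(k^{-1}\Delta_w)$, with kernel $p(x,y)$ relative to $\MA(w)$. Uniformly on bounded families,
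\begin{gather}
Q_w(x,\cdot)\leq Ck^n\mu,\qquad \|(Q_w-P_w)f\|\leq Ck^{-1}\|f\|,\label{QP}\\
\int_Xp(x,\cdot)\log p(x,\cdot)\,\MA(w)=\log N_k-n+O(k^{-1}).\label{entropy}
\end{gather}
Indeed, take normal coordinates at $x$ with $\omega_w=dd^c|z|^2$ at $x$. The expansion of the heat kernel gives $p=N_ke^{-k|z|^2}(1+O(|z|^2+k^{-1}))$ near $x$. By the off-diagonal expansion of the Bergman kernel (\cite{dlm}, \cite[Chapter 4]{mm}), whose term of order $k^{-1/2}$ vanishes in the K\"ahler case, the density of $Q_w(x,\cdot)$ near $x$ is
\[
N_k\big(e^{-k|z|^2}+O(k^{-1}e^{-c\sqrt k|z|})\big)+O(k^{-\infty}).
\]
Both densities are $O(k^{-\infty})$ away from $x$. Integration gives (\ref{QP}) and (\ref{entropy}).

We use the Ohsawa-Takegoshi theorem in the following form (see \cite{de}). Let $Y$ be a point of $X$, or a member of a fixed compact family of smooth divisors in some $|jL|$. There are $a_0,C$ such that, for $k\geq a_0$ and bounded $\omega$-psh $u$, every section of $kL|_Y$ has an extension $s$ with
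\begin{equation}\label{OT}
\int_X|s|^2e^{-(k-a_0)u}\omega^n\leq C\int_Y|s|^2e^{-(k-a_0)u}\omega^{\dim Y}.
\end{equation}

\subsection{Energy functionals}\label{energy}

For a submanifold $Z$ of dimension $d$ and a bounded $\omega$-psh function $u$, put
\[
\E_Z(u)=\frac1{(d+1)!}\sum_{i=0}^d\int_Zu\,\omega_u^i\wedge\omega^{d-i},\qquad
E=\frac{n!}{\int_X\omega^n}\,\E_X .
\]
The following facts are standard (\cite{bbgz,gz}).
\begin{itemize}
\item[(P1)] $\E_Z$ is increasing, concave and upper semicontinuous in $L^1(Z)$, with differential $\omega_u^d/d!$. It is convex along plurisubharmonic paths and affine along weak geodesics.
\item[(P2)] If $f$ is smooth, the largest $\omega$-psh function $v\leq f$ is continuous, $\omega_f\geq0$ on $\{v=f\}$, and $\omega_v^n={\bf1}_{\{v=f\}}\omega_f^n$ (\cite{be1}).
\item[(P3)] For small $\alpha>0$, $\int e^{-\alpha(u-\sup u)}\mu$ is bounded over all $\omega$-psh $u$. For every $q>0$, $\int e^{-qu}\mu$ is bounded on $\{\sup u\leq C,\ E(u)\geq-C\}$.
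\item[(P4)] If a bounded $\omega$-psh function $u$ maximizes $w\mapsto E(w)-\int w\,\mu_u$, then $\MA(u)=\mu_u$ (\cite[Theorem A]{bbgz}). A bounded solution of this equation is smooth (\cite{szt}), and $\omega_u$ is then K\"ahler-Einstein.
\end{itemize}

The finite dimensional counterparts of the energy are
\[
W_k(u)=-\log\det\frac{H_k(u)}{H_k(0)},\qquad E_k(u)=\frac{W_k(u)}{kN_k}.
\]
The trace of $H_k(T_ku)$ relative to $H_k(u)$ is $N_k$. So the inequality of the arithmetic and geometric means gives
\begin{equation}\label{amgm}
E_k(T_ku)\geq E_k(u).
\end{equation}
For an $H_k(u)$-orthonormal basis $\{s_i\}$ we also put
\[
\Lambda_u(f)=-\log\det\Big(\int_X\langle s_i,s_j\rangle e^{-f-ku}\mu_u\Big).
\]
This determinant is the integral of $e^{-\sum f(x_i)}$ against a probability measure on $X^{N_k}$. Hence $\Lambda_u$ is increasing and concave, $\Lambda_u(0)=0$, and
\begin{equation}\label{tangent}
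\Lambda_u(f)\leq N_k\int_Xf\rho_k(u)\,\mu_u .
\end{equation}

\subsection{K\"ahler-Einstein potentials}\label{kepot}

Let $\K$ be the set of smooth $\kappa$ such that $\omega_\kappa$ is K\"ahler-Einstein and $\F(\kappa)=0$. It is closed under uniform limits, by (P4) and the continuity of the Monge-Amp\`ere operator. Suppose that $\omega$ is K\"ahler-Einstein. If $\lambda\leq0$, then $\K=\{0\}$. If $\lambda>0$, we use the following results.
\begin{itemize}
\item[(K1)] The Ding functional $\F-E$ is nonnegative and vanishes on $\K$ (\cite[Theorem D]{bbgz}). By Darvas and Rubinstein \cite{dr}, for K\"ahler potentials $u$,
\[
\F(u)-E(u)\geq c\inf_{\kappa\in\K}\big(\sup(u-\kappa)-E(u)\big)-C .
\]
\item[(K2)] For $\kappa\in\K$ there is an automorphism $g$ with $g^*\omega_\kappa=\omega$ (\cite{bm}). Hence the map $\tau_\kappa u=(u-\kappa)\circ g$ sends $\kappa$ to $0$, commutes with $T_k$ and $S_k$, and preserves $\F$, $E$, $\K$ and uniform distances.
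\item[(K3)] The nonzero eigenvalues of $-\Delta$ are at least $\lambda$, and the gradients of the functions in $\ker(\Delta+\lambda)$ are holomorphic (Lichnerowicz, Matsushima; see \cite{bm}). Their flows give, for each $f\in\ker(\Delta+\lambda)$, elements $\ep f+O(\ep^2)$ of $\K$.
\end{itemize}
We also need the implication, for $\kappa,\kappa'\in\K$,
\begin{equation}\label{gauge}
E(u)\geq-C,\quad u\leq\kappa+C,\quad u\leq\kappa'+C\quad\Longrightarrow\quad\|\kappa-\kappa'\|\leq C'.
\end{equation}
To see this, let $I(u,v)=\int(u-v)(\MA(v)-\MA(u))$. The hypotheses bound $I(u,\kappa)$ and $I(u,\kappa')$, and hence $I(\kappa,\kappa')$ by the quasi-triangle inequality of \cite{bbegz}. Since $E(\kappa)=E(\kappa')$,
\[
\sup(\kappa'-\kappa)\leq\int_X(\kappa'-\kappa)\MA(\kappa)+C\leq I(\kappa,\kappa')+C,
\]
where $C$ is independent of $\kappa$ by (K2). Now exchange $\kappa$ and $\kappa'$.

\section{Variation of determinants with the level}

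In this section we prove the following estimate. It does not require a K\"ahler-Einstein metric.

\begin{proposition}\label{lower}
If $\lambda>0$, then $E(u_m)$ is bounded below. $\square$
\end{proposition}

\subsection{Rough estimates}

Let $Z$ be $X$ or a member of a compact family of smooth divisors, and let $d=\dim Z$. For a positive hermitian form $H$ on $H^0(Z,kL)$, let $W_Z(H)$ be minus the logarithm of its determinant relative to $\int_Z|s|^2\omega^d$. Note that $W_k(u)=W_X(H_k(u))+O(k^n)$. The next lemma holds for every $\lambda$. Its convexity arguments follow \cite[Section 7]{bbgz}.

\begin{lemma}\label{det}
Let $\ell\geq\log k$, and let $u$ be continuous and $\omega$-psh with $\|u\|\leq\ell$.
\begin{enumerate}
\item If $H(s,s)\leq e^\ell\int_Z|s|^2e^{-ku}\omega^d$ for all $s$, then $W_Z(H)\geq k^{d+1}\E_Z(u)-Ck^d\ell$.
\item If $H(s,s)\geq e^{-\ell}\sup_Z|s|^2e^{-ku}$ for all $s$, then $W_Z(H)\leq k^{d+1}\E_Z(u)+Ck^d\ell$. $\square$
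\end{enumerate}
\end{lemma}
{\em Proof}. Let $\{s_i\}$ be orthonormal for $\int_Z|s|^2\omega^d$. Then $B=\sum|s_i|^2=\frac{k^d}{d!}(1+O(k^{-1}))$ in $C^2(Z)$.

(1) Let $\phi_t$ be the weak geodesic on $Z$ from $0$ to $u$. We have $|\phi_t|\leq t\ell$ and $t\E_Z(u)=\E_Z(\phi_t)\leq\int_Z\phi_t\,\omega^d/d!$. Choose $a_0$ with $a_0\omega+\mathrm{Ric}(\omega|_Z)\geq0$ on $Z$. By Berndtsson's positivity of direct images \cite{bn1}, which extends to bounded weights by regularization, the function
\[
t\longmapsto W_Z\Big(\int_Z|s|^2e^{-(k-a_0)\phi_t}\omega^d\Big)
\]
is convex. It vanishes at $0$, where its right derivative is
\[
(k-a_0)\int_Z\dot\phi_0B\,\omega^d\geq k^{d+1}\E_Z(u)-Ck^d\ell .
\]
Its value at $1$ is at most $W_Z(H)+Ck^d\ell$.

(2) Choose the $s_i$ orthogonal for $H$, with $H(s_i,s_i)=e^{-k\theta_i}$. The hypothesis gives $\theta_i\leq C\ell$. Replace $\theta_i$ by $\max(\theta_i,-\ell)$. Then $W_Z(H)\leq k\sum\theta_i$, $|\theta_i|\leq C\ell$, and $e^{k\theta_i}|s_i|^2\leq e^{C\ell+ku}$. The path $v_t=k^{-1}\log\sum e^{tk\theta_i}|s_i|^2$ is plurisubharmonic, with $v_0=O(\ell/k)$ and $v_1\leq u+C\ell/k$. By (P1),
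\[
\E_Z(u)+\frac{C\ell}k\geq\frac d{dt}\Big|_{t=0}\E_Z(v_t)
=\sum_i\theta_i\int_Z\frac{|s_i|^2}B\frac{\omega_{v_0}^d}{d!}
=k^{-d}\sum_i\theta_i+O\Big(\frac\ell k\Big).\quad\square
\]

\begin{lemma}\label{rough}
If $\lambda>0$, then $\|u_m\|\leq C(\log m)^2$ and $u_{m+1}\geq u_m-C(\log m)^2/m$. $\square$
\end{lemma}
{\em Proof}. The reproducing kernel of $H_k(0)$ at $x$ is a section with $|s(x)|^2\geq c\sup|s|^2$. Since $\mu_u$ has mass one, (\ref{extremal}) gives $\inf T_ku\geq\inf u-Ck^{-1}\log k$. Summing, we get $\inf u_m\geq-C(\log m)^2$. For small $\alpha\in(0,\lambda)$, (P3) gives
\[
e^{-\lambda\F(u_m)}\leq Ce^{-\alpha\sup u_m-(\lambda-\alpha)\inf u_m}.
\]
As $\F(u_m)$ is nonincreasing, $\sup u_m\leq C(\log m)^2$. The last assertion follows from this bound, (\ref{extremal}), and (\ref{OT}) with $Y$ a point. $\square$

\subsection{Comparison of consecutive levels}

Fix $a$ such that $jL$ is very ample for all $j\geq a$. For $j=a,a+1$, choose a smooth probability density on $H^0(X,jL)$, compactly supported among the sections $\sigma$ with smooth divisor $Y_\sigma$. We denote the average over $\sigma$ by $\mathbb E$. As $|jL|$ is base point free, the value $\sigma(x)$ has a smooth density depending smoothly on $x$. Hence $g_j=\mathbb E\log|\sigma|^2$ is smooth, and
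\begin{equation}\label{average}
\mathbb E[Y_\sigma]=j\omega+dd^cg_j,\qquad
\mathbb E\log(|\sigma|^2+m^{-1})=g_j+O(m^{-1}\log m).
\end{equation}
Put $\E^{(j)}=\mathbb E\,\E_{Y_\sigma}$ and $\mathcal G=\E_X+\E^{(a)}+\E^{(a+1)}$.

Assume $\lambda>0$, fix $m$, and write
\[
\ell=(\log m)^2,\qquad u=u_m,\qquad u'=u_{m+a+1}+C\ell/m .
\]
By Lemma \ref{rough} we can choose $C$ so that $u'\geq u$. For $m-a\leq k\leq m+1$ we have
\begin{equation}\label{sandwich}
e^{-C\ell}\sup_X|s|^2e^{-ku'}\leq H_k(u)(s,s)\leq e^{C\ell}\int_X|s|^2e^{-ku}\omega^n .
\end{equation}
The second inequality is clear. For the first, given $x$, take a section $s'$ of $(m+a+1-k)L$ with $|s'|\leq1$ and $|s'(x)|\geq c$. By Lemma \ref{rough},
\[
H_{m+a+1}(u_{m+a})(ss',ss')\leq e^{C\ell}H_k(u)(s,s),
\]
and we apply (\ref{extremal}) to $ss'$ at $x$.

The gap in (\ref{sandwich}) is measured by
\[
\delta=\delta_m:=\mathcal G(u')-\mathcal G(u)+\ell/m .
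\]
Each of the three terms of $\mathcal G$ is increasing, and $\ell/m\leq\delta\leq C\ell$. The essential point is that the sum of the $\delta_m$ telescopes:
\begin{equation}\label{telescope}
\sum_{M\leq m<2M}\delta_m\leq C(\log M)^2 .
\end{equation}
Lemma \ref{det} and (\ref{sandwich}) give
\begin{equation}\label{W}
W_k(u)=k^{n+1}\big(\E_X(u)+O(\delta)\big)\qquad(m-a\leq k\leq m+1).
\end{equation}
From now on let $k=m-a$, and take $\Lambda_u$ at this level.

\begin{lemma}\label{slope}
If $f$ is smooth, $\|f\|\leq C\ell$ and $dd^cf\leq C(\omega+\omega_u)$, then
\[
m^{-n}\Lambda_u(f)\geq\frac1{n!}\int_Xf\,\omega_u^n-C'\sqrt{\ell\delta}.\quad\square
\]
\end{lemma}
{\em Proof}. We make an argument of \cite{bb} quantitative. Put $t=\sqrt{\delta/\ell}$, so that $m^{-1/2}\leq t\leq C$. Let $v$ be the largest $\omega$-psh function below $u+tf$. By (P2), both $\omega_v^n$ and $\omega_u^n$ are dominated by $(\omega_u+Ct(\omega+\omega_u))^n$, whose mass exceeds theirs by $O(t)$. So $\omega_v^n-\omega_u^n$ has total variation $O(t)$. By (P1) and (P2),
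\[
n!\big(\E_X(v)-\E_X(u)\big)\geq\int_X(v-u)\omega_v^n=t\int_Xf\omega_v^n\geq t\int_Xf\omega_u^n-C\ell t^2 .
\]
Since $kt\geq1$ and $\Lambda_u$ is concave, Lemma \ref{det}(1) and (\ref{W}) give
\[
kt\,\Lambda_u(f)\geq\Lambda_u(ktf)\geq k^{n+1}\big(\E_X(v)-\E_X(u)-C\delta\big).
\]
Divide by $k^{n+1}t$ and use $\ell t=\delta/t=\sqrt{\ell\delta}$. Replacing $k^n$ by $m^n$ costs $O(\ell/m)$. $\square$

\begin{lemma}\label{level}
$|E_{m+1}(u_m)-E_m(u_m)|\leq Cm^{-1}\sqrt{\ell\delta_m}$. $\square$
\end{lemma}
{\em Proof}. For $j\in\{a,a+1\}$ consider the exact sequence
\[
0\to H^0(X,kL)\stackrel{\sigma}{\longrightarrow}H^0(X,(k+j)L)\to H^0(Y_\sigma,(k+j)L)\to0 .
\]
Let $q_\sigma(u)$ be the value of $W_{Y_\sigma}$ on the quotient form of $H_{k+j}(u)$. Taking determinants, we obtain
\begin{equation}\label{exact}
W_{k+j}(u)-W_k(u)=\Lambda_u(ju-\log|\sigma|^2)+q_\sigma(u)-\Lambda_0(-\log|\sigma|^2)-q_\sigma(0).
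\end{equation}
The quotient form is bounded above by (\ref{OT}) and below by (\ref{sandwich}). Lemma \ref{det} on $Y_\sigma$ therefore gives
\begin{equation}\label{quot}
m^{-n}\,\mathbb Eq_\sigma(u)=\E^{(j)}(u)+O(\delta).
\end{equation}
We claim that
\begin{equation}\label{sub}
m^{-n}\,\mathbb E\Lambda_u(ju-\log|\sigma|^2)=\frac1{n!}\int_X(ju-g_j)\omega_u^n+O(\sqrt{\ell\delta}).
\end{equation}
For the lower bound, apply Lemma \ref{slope} to the smaller function $f=ju-\log(|\sigma|^2+m^{-1})$, which satisfies $dd^cf\leq j\omega_u$, and use (\ref{average}). For the upper bound, concavity gives
\[
\mathbb E\Lambda_u(ju-\log|\sigma|^2)\leq\Lambda_u(ju-g_j)\leq-\Lambda_u(g_j-ju),
\]
and Lemma \ref{slope} applies to $g_j-ju$.

Since (\ref{sandwich}) also holds with $u=u'=0$, so do (\ref{quot}) and (\ref{sub}). By (\ref{average}) and integration by parts,
\[
n!\,\E^{(j)}(u)=j\sum_{i=0}^{n-1}\int_Xu\,\omega_u^i\wedge\omega^{n-i}+\int_Xg_j(\omega_u^n-\omega^n).
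\]
When we average (\ref{exact}), the terms containing $g_j$ cancel, and
\[
W_{k+j}(u)-W_k(u)=m^n\big(j(n+1)\E_X(u)+O(\sqrt{\ell\delta})\big).
\]
Subtract the case $j=a$ from the case $j=a+1$ and use (\ref{W}). This gives
\[
W_{m+1}(u)=\Big(1+\frac{n+1}m\Big)W_m(u)+O(m^n\sqrt{\ell\delta}).
\]
Since $N_m$ is a polynomial of degree $n$ for large $m$, the ratio of $(m+1)N_{m+1}$ to $mN_m$ is $1+\frac{n+1}m+O(m^{-2})$. The lemma follows. $\square$\vspace{3mm}

\noindent{\em Proof of Proposition \ref{lower}}. By (\ref{telescope}) and the Cauchy-Schwarz inequality, the errors in Lemma \ref{level} for $M\leq m<2M$ have sum $O(M^{-1/2}(\log M)^2)$. So they are summable over all $m$. By (\ref{amgm}), $E_m(u_m)\geq E_m(u_{m-1})$. Hence $E_m(u_{m-1})$ is bounded below. Finally, (\ref{extremal}) and Lemma \ref{det}(2) give $E_m(u_{m-1})\leq E(u_m)+C\ell/m$. $\square$

\section{Uniform estimates}

\subsection{A consequence of the Santal\'o inequality}

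Let $\Phi$ be an even convex function on $\mathbb R^{2n}$ with $0<\int e^{-\Phi}<\infty$, and let $\Phi^*$ be its Legendre transform. Ball's functional Santal\'o inequality (see \cite{akm}) states that
\begin{equation}\label{ball}
\int e^{-p\Phi}\int e^{-p\Phi^*}\leq(2\pi/p)^{2n}\qquad(p>0).
\end{equation}
The next lemma takes the place of the area formula in the Alexandrov-Bakelman-Pucci method.

\begin{lemma}\label{abp}
Let $v$ be continuous on a nonempty open set $U\subset\mathbb R^{2n}$, and let $M:\mathbb R^{2n}\to\mathbb R$ be concave. Suppose that
\[
G(y,\xi):=v(y)-\xi\cdot y-M(\xi)\geq0\quad\mbox{on }U\times\mathbb R^{2n}.
\]
Then for every convex body $\Xi$, every $p>0$ and every $g\in L^2(U)$,
\[
\frac1{|\Xi|}\int_\Xi\int_Ue^{-pG}|g|\,dy\,d\xi\leq\Big(\frac{4\pi}p\Big)^n|\Xi|^{-1/2}\|g\|_{L^2}.\quad\square
\]
\end{lemma}
{\em Proof}. The function $\Phi_\xi(\eta)=2M(\xi)-M(\xi+\eta)-M(\xi-\eta)$ is even and convex. Let $-y_0$ be a supergradient of $M$ at $\xi$. From $M(\xi-\eta)\leq M(\xi)+\eta\cdot y_0$ and $G(y,\xi+\eta)\geq0$ we get
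\[
\Phi_\xi(\eta)\geq\eta\cdot(y-y_0)-G(y,\xi).
\]
Thus $G(y,\xi)\geq\Phi_\xi^*(y-y_0)$. Since $U$ is open and $\Phi_\xi$ is even, we also see that $e^{-\Phi_\xi}$ is integrable. Put $b(y)=\int_\Xi e^{-pG}d\xi$. We have $G(y,\xi+\eta)+G(y,\xi-\eta)=2G(y,\xi)+\Phi_\xi(\eta)$. Hence, by (\ref{ball}),
\[
\int_Ub^2\leq2^{2n}\int_\Xi\Big(\int_Ue^{-pG(y,\xi)}dy\Big)\Big(\int e^{-p\Phi_\xi}\Big)d\xi\leq\Big(\frac{4\pi}p\Big)^{2n}|\Xi| .
\]
Now apply the Cauchy-Schwarz inequality to $\int b|g|$. $\square$\vspace{3mm}

A \emph{segment} will mean a sequence $(v_k)_{m\leq k\leq2m}$ of continuous $\omega$-psh functions with $v_k=T_kv_{k-1}$. We write $v^-=\max(-v,0)$.

\begin{lemma}\label{smoothing}
Let $\lambda\geq0$, $q\geq2\lambda+4$, $m\geq2q$ and $B\geq0$. If a segment satisfies $|\F(v_k)|\leq1$ and $\|e^{-qv_k}\|_{L^2(\mu)}\leq e^B$ for all $k$, then
\[
\|v_{2m}^-\|\leq e^{-q/4}\|v_m^-\|+C\,\frac{B+\log q}q,
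\]
where $C$ depends only on $(X,L,h)$. $\square$
\end{lemma}
{\em Proof}. Cover $X$ by finitely many relatively compact coordinate balls. Choose a smooth map $\iota:X\to\mathbb R^D$ such that the real coordinates of each ball are among its components. Put $w_\xi=\xi\cdot\iota$. If $c$ is small, the $w_\xi$ with $\xi\in[-c/q,c/q]^D$ lie in a bounded family independent of $q$. Set
\[
M_k(\xi)=\inf(v_k-w_\xi),\qquad G=v_{k-1}-w_\xi-M_{k-1}(\xi),\qquad p=k+\lambda-q .
\]
Apply (\ref{berezin}) with $w=w_\xi$. Using (\ref{tyz}), (\ref{QP}) and $|qw_\xi|\leq C$, we get
\[
e^{-kM_k}\leq Ck^n\int_Xe^{-(k+\lambda)(v_{k-1}-w_\xi)}\mu\leq Ck^ne^{-pM_{k-1}}\int_Xe^{-pG}e^{-qv_{k-1}}\mu .
\]
On each ball, apply Lemma \ref{abp} to the corresponding $2n$ components of $\xi$, keeping the others fixed. As $p\geq k/2$, the average of $e^{-kM_k+pM_{k-1}}$ over the cube is at most $Cq^ne^B$. By Jensen's inequality, the averages $\bar M_k$ satisfy
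\[
\bar M_k\geq\Big(1-\frac{q-\lambda}k\Big)\bar M_{k-1}-\frac{C(B+\log q)}k .
\]
The product of the factors $1-(q-\lambda)/k$ for $m<k\leq2m$ is at most $e^{-q/4}$. Since $\bar M_k=\inf v_k+O(1/q)$, iteration gives the lemma. $\square$

\subsection{Cluster points}

\begin{lemma}\label{cluster}
Let $\lambda\geq0$. Consider a sequence of segments with $m\to\infty$, $\|v_m\|\leq C$ and $\max_k|\F(v_k)|\to0$. Along a subsequence, $v_{2m}$ converges uniformly to an element of $\K$. $\square$
\end{lemma}
{\em Proof}. By (\ref{lip}) and (\ref{tyz}), all the $v_k$ are uniformly bounded. Write $\rho_k=\rho_k(v_{k-1})$ and $e_k=e_k(v_{k-1})$. By (\ref{diss}), $\sum_ke_k/k\to0$. Pinsker's inequality gives $\int|\rho_k-1|\mu_{v_{k-1}}\leq\sqrt{2e_k}$. Since $\log\rho_k\leq\rho_k-1$, it follows that $\int|\log\rho_k|\mu_{v_{k-1}}\leq e_k+\sqrt{2e_k}$. Therefore
\[
\sum_{m<k\leq2m}\|v_k-v_{k-1}\|_{L^1}\leq C\sum_{m<k\leq2m}\frac{e_k+\sqrt{e_k}}k\longrightarrow0 .
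\]
Along a subsequence, $v_k$ converges in $L^1$, uniformly in $k$, to a bounded $\omega$-psh function $\kappa$ with $\F(\kappa)=0$.

Choose $k=k(m)$ with $e_k\to0$. Then $\rho_k\mu_{v_{k-1}}\to\mu_\kappa$ in total variation. For a smooth K\"ahler potential $w$, (\ref{tangent}) gives
\[
E_k(w)\leq E_k(v_{k-1})+\int_X(w-v_{k-1})\rho_k\,\mu_{v_{k-1}}+O(k^{-1}).
\]
By Lemma \ref{det}, $E_k(w)\geq E(w)-o(1)$ and $E_k(v_{k-1})\leq E(v_k)+o(1)$. By upper semicontinuity,
\[
E(w)\leq E(\kappa)+\int_X(w-\kappa)\mu_\kappa .
\]
This extends to all $\omega$-psh $w$ by decreasing approximation. So $\kappa\in\K$ by (P4).

Take $he^{-\kappa}$ as the reference metric, so that $\kappa=0$. Hartogs' lemma gives $\sup v_{2m}\to0$. For each fixed $q$, Lemma \ref{smoothing} applies with $B=1$ once $m$ is large. Letting $m\to\infty$ and then $q\to\infty$, we get $\|v_{2m}^-\|\to0$. $\square$

\begin{proposition}\label{approach}
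If $\K\neq\emptyset$, then $\liminf_{m\to\infty}\inf_{\kappa\in\K}\osc(u_m-\kappa)=0$. $\square$
\end{proposition}
{\em Proof}. We may assume that $\omega$ is K\"ahler-Einstein. If $\lambda<0$, then (\ref{lip}) and (\ref{ke}) give $\osc u_k\leq(1+\lambda/k)\osc u_{k-1}+Ck^{-3}$, so $\osc u_k\to0$.

If $\lambda=0$, the same estimates show that $\|u_k\|$ is bounded. After subtracting a constant from the whole orbit, $\F(u_k)$ decreases to $0$, and Lemma \ref{cluster} applies.

Let $\lambda>0$. By Proposition \ref{lower}, (K1) and (\ref{diss}),
\[
-C\leq E(u_k)\leq\F(u_k)\leq C .
\]
Again we may assume that $\F(u_k)$ decreases to $0$. By (K1) there are $\kappa_m\in\K$ with $u_m\leq\kappa_m+C$. Consider the segment $v_k=\tau_{\kappa_m}u_k$, $m\leq k\leq2m$. By (\ref{lip}) we have $\sup v_k\leq C$, and by (K2) we have $E(v_k)\geq-C$. So (\ref{gauge}), applied to $u_{2m}$, gives $\|\kappa_{2m}-\kappa_m\|\leq C$. By (P3), Lemma \ref{smoothing} applies with $q=2\lambda+4$ and $B$ independent of $m$. Hence
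\[
\|(u_{2m}-\kappa_{2m})^-\|\leq e^{-1}\|(u_m-\kappa_m)^-\|+C .
\]
Thus $\|u_m-\kappa_m\|$ is bounded as $m$ runs through the powers of $2$. Apply Lemma \ref{cluster} to these segments and use (K2). $\square$

\section{Linearization of the dynamical system}

In this section $\omega$ is K\"ahler-Einstein. We compare an orbit with a smooth approximate orbit. Their difference is assumed small only in the uniform norm.

\begin{proposition}\label{linear}
Fix integers $A\geq1$ and $R\geq2$. Let $m\to\infty$ along a sequence. For each $m$, suppose given $\ep\geq m^{-A}$, continuous functions $v_k$ and smooth functions $w_k$ $(m\leq k\leq Rm)$. Assume that $\ep\to0$ and that, uniformly in $k$,
\begin{gather*}
v_k=S_kv_{k-1},\qquad\|v_m-w_m\|\leq\ep,\\
w_k\to0\mbox{ in }C^\infty,\qquad\|w_k-S_kw_{k-1}\|=o(\ep/m).
\end{gather*}
Put $V_k=(v_k-w_k)/\ep$ and $t_k=\log(k/m)$. Then there is a smooth solution $V$ of
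\begin{equation}\label{heat}
\partial_tV=(\Delta+\lambda)V,\qquad\|V(t)\|\leq e^{\lambda t}
\end{equation}
on $X\times(0,\log R]$ such that, along a subsequence, $\|V_k-V(t_k)\|\to0$ uniformly for $t_k$ bounded away from $0$. $\square$
\end{proposition}
{\em Proof}. We use upper and lower limits as in \cite{bs}, and slide test functions from below as in \cite{sv}. By (\ref{lip}), $\|V_k\|\leq e^{\lambda t_k}+o(1)$. By (\ref{tyz}), for $f$ in a bounded subset of $C^\infty(X)$,
\begin{equation}\label{consistent}
S_k(w_{k-1}+\ep f)=w_k+\ep f+\frac\ep k\big((\Delta+\lambda)f+o(1)\big).
\end{equation}

\noindent{\em Step 1. A linear upper bound.} Let $P_k=\exp(k^{-1}\Delta_{w_{k-1}})$. Put $\chi_k(y)=y$ if $m\ep\geq1$, and $\chi_k(y)=(e^{k\ep y}-1)/(k\ep)$ if $m\ep<1$. On bounded intervals, $c\leq\chi_k'\leq C$ and $\chi_k-\chi_{k-1}=O(1/m)$. We claim that
\begin{equation}\label{upper}
\chi_k(V_k)\leq P_k\big(\chi_{k-1}(V_{k-1})\big)+C/m .
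\end{equation}
Write $w=w_{k-1}$ and $v=\ep V_{k-1}$. If $m\ep<1$, then (\ref{berezin}) gives $e^{k\ep V_k}\leq Q_w(e^{k\ep V_{k-1}})+C\ep$, and (\ref{upper}) follows from (\ref{QP}).

Suppose $m\ep\geq1$. Let $s$ be a section with $\int|s|^2e^{-(k+\lambda)(w+v)}\mu=1$, and put $\psi=\log|s|^2-kw$. Since $\Delta_w\psi\geq-kn$, we have $\psi\leq P_k\psi+n$. The normalization of $s$ reads $\int e^{\psi-(k+\lambda)v-F_0(w)}\MA(w)=1$. Jensen's inequality for the measure $p(x,\cdot)\MA(w)$ and (\ref{entropy}) give
\[
P_k\psi\leq(k+\lambda)P_kv+P_kF_0(w)+\log N_k-n+C/k .
\]
Take the supremum over $s$, and use $P_kF_0(w)=F_0(w)+O(1/k)$ and (\ref{tyz}). We obtain
\[
S_k(w+v)-S_kw\leq(1+\lambda/k)P_kv+Ck^{-2}.
\]
Division by $\ep\geq1/m$ proves (\ref{upper}).

We also note that, in the operator norm on $C^0(X)$,
\begin{equation}\label{product}
P_{k'}\cdots P_{k+1}-e^{(t_{k'}-t_k)\Delta}\longrightarrow0
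\end{equation}
if $t_{k'}-t_k$ is bounded below by a positive number. Indeed, the product is the evolution operator of a heat equation whose coefficients are piecewise constant in time and tend to those of $\Delta$ in $C^\infty(X)$. For bounded initial data, energy estimates bound all spatial derivatives at positive times. So weak-$*$ convergent data give uniformly convergent solutions at positive times, and testing against smooth functions identifies the limit.\vspace{2mm}

\noindent{\em Step 2. Low values are taken on a set of definite size.} Pass to a subsequence along which the graphs $\{(x,t_k,V_k(x))\}$ converge in the Hausdorff distance. Let $a\leq b$ be the extreme points of the fiber of the limit over $(x_0,t_0)$, where $t_0>0$. Suppose that $\beta:=(b-a)/6>0$.

Choose a smooth function $f_0$, equal to $a$ near $x_0$, such that $V_k\geq f_0-\beta$ on $X$ when $t_k$ is near $t_0$ and $m$ is large. Take real coordinates $y$ centered at $x_0$, with balls $B_r$. Choose cutoff functions $0\leq\zeta_1,\zeta_2\leq1$ supported in $B_1,B_2$ respectively, with $\zeta_1(0)=1$ and $\zeta_2=1$ on $B_1$. For small $r$ put
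\[
f_\xi=f_0+\beta\big(3\zeta_1(y/r)+\zeta_2(y/r)\,\xi\cdot y/r\big),\qquad M_k(\xi)=\inf(V_k-f_\xi),
\]
and $G_k=V_k-f_\xi-M_k(\xi)$. We consider $|\xi|\leq1/8$. Below, $r$ is fixed while $m\to\infty$, and $c,C$ do not depend on $r$.

Apply (\ref{berezin}) with $w=w_{k-1}+\ep f_\xi$. By (\ref{consistent}),
\[
e^{-k\ep(V_k-f_\xi)}\leq e^{C\ep/r^2}Q_w\big(e^{-k\ep(V_{k-1}-f_\xi)}\big).
\]
Put $p=mr^2$. Raise this inequality to the power $p/(k\ep)\geq1$ and use Jensen's inequality. Together with (\ref{QP}) this gives
\begin{equation}\label{contact}
M_k\geq M_{k-1}-\frac Cp,\qquad e^{-p(M_k-M_{k-1})}\leq Cm^n\int_Xe^{-pG_{k-1}}\mu .
\end{equation}
For $t_k$ near $t_0$ we have $M_k\geq-5\beta$. By the definition of $a$, there are indices with $t_k\to t_0$ and $M_k\leq-3\beta+o(1)$. So the first inequality in (\ref{contact}) gives $\theta>0$, independent of $r$, such that
\[
-5\beta\leq M_k(\xi)\leq-\tfrac52\beta\qquad\mbox{when }t_0-2\theta r^2\leq t_k\leq t_0-\theta r^2 .
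\]
There are at least $cp$ such indices. For one of them, the average of $p(M_{k+1}-M_k)$ over $\xi$ is at most $C$. Fix this $k$ and put
\[
D=\{y\in B_r:\ V_k(y)\leq a+2\beta\}.
\]
Outside $D$ we have $V_k-f_\xi\geq-\frac54\beta$, hence $G_k\geq\beta$. Average the second inequality in (\ref{contact}) over $\xi$, for the step from $k$ to $k+1$. Apply Jensen's inequality on the left, and Lemma \ref{abp} on the right with $U=B_r$ and $g={\bf1}_D$. The slopes $\beta\xi/r$ fill a ball of volume $cr^{-2n}$, so
\[
c\leq Cm^ne^{-p\beta}+Cm^np^{-n}r^n|D|^{1/2}=o(1)+Cr^{-n}|D|^{1/2}.
\]
Thus $|D|\geq cr^{2n}$.\vspace{2mm}

\noindent{\em Step 3. Convergence.} Choose $x'\to x_0$ and $t_{k'}\to t_0$ with $V_{k'}(x')\to b$. Iterating (\ref{upper}) from $k$ to $k'$ and using (\ref{product}), we get
\[
\chi_k(b)\leq\big(e^{(t_0-t_k)\Delta}\chi_k(V_k)\big)(x')+Cr^2+o(1).
\]
The time $t_0-t_k$ is comparable to $r^2$. So the heat kernel centered at $x'$ gives mass at least $c$ to $D$, where $V_k\leq b-4\beta$. Its mass outside $B_{\sqrt r}$ tends to zero with $r$. On $B_{\sqrt r}$, the definition of $b$ shows that $\limsup_m\sup V_k$ exceeds $b$ by at most a quantity tending to zero with $r$. Letting $m\to\infty$ and then $r\to0$, we obtain $0\leq-c\beta$, a contradiction.

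Hence $a=b$ at every point with $t_0>0$. This means that $V_k$ converges locally uniformly to a continuous function $V$. Given $t'>0$ and a smooth function $f$, put $f(t)=e^{(t-t')(\Delta+\lambda)}f$ for $t\geq t'$. By (\ref{consistent}), $w_k+\ep f(t_k)$ satisfies the recursion up to $o(\ep/m)$. Then (\ref{lip}) gives $\|V(t)-f(t)\|\leq C\|V(t')-f\|$. Letting $f\to V(t')$ proves (\ref{heat}). $\square$

\section{Proof of Theorem \ref{main}}

\subsection{Divergence}

Suppose that $\K=\emptyset$, so that $\lambda>0$. By Proposition \ref{lower} and (\ref{diss}),
\[
\sup u_m\geq E(u_m)\geq-C,\qquad\inf u_m\leq\F(u_m)\leq C .
\]
If $\osc u_m$ were bounded along a subsequence, so would be $\|u_m\|$. The monotone sequence $\F(u_m)$ would then have a finite limit, which we may take to be $0$. Lemma \ref{cluster} would give an element of $\K$. This proves (2).

\subsection{Uniform convergence modulo constants}

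Now let $\omega$ be K\"ahler-Einstein and $0<\gamma<\min(2,\nu-\lambda)$. Expand a solution of (\ref{heat}) in eigenfunctions, using (K3) if $\lambda>0$. We find $f\in\ker(\Delta+\lambda)$ of mean zero such that
\[
\|f\|\leq C_1,\qquad\osc\big(V(\log R)-f\big)\leq C_1R^{-(\nu-\lambda)},
\]
with $C_1$ independent of $V$ and of $R\geq2$. If $\lambda\leq0$, then $f=0$. Fix $R$ with $C_1R^{-(\nu-\lambda)}\leq\frac12R^{-\gamma}$.

\begin{lemma}\label{decay}
There is $\eta>0$ with the following property. If $m^{-\gamma}\leq\ep\leq\eta$, $\kappa\in\K$ and $\osc(u_m-\kappa)\leq\ep$, then some $\kappa'\in\K$ satisfies
\[
\osc(u_{Rm}-\kappa')\leq R^{-\gamma}\ep,\qquad\|\kappa'-\kappa\|\leq(C_1+1)\ep.\quad\square
\]
\end{lemma}
{\em Proof}. Suppose there are counterexamples with $\ep\to0$, and hence $m\to\infty$. By (K2) we may assume $\kappa=0$. Let $v_k$ be the orbit of $\{S_k\}$ with $v_m=u_m-\inf u_m$. By (\ref{ke}) and $\gamma<2$, Proposition \ref{linear} applies with $w_k=0$ and $A=2$. So $v_{Rm}=\ep V(\log R)+o(\ep)$ along a subsequence. The element $\kappa'=\ep f+O(\ep^2)$ of $\K$ then has the required properties, a contradiction. $\square$\vspace{3mm}

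By Proposition \ref{approach}, the hypothesis of the lemma holds with $\ep=\eta$ for some $m$. Iteration gives $\kappa_j\in\K$ such that $\osc(u_{R^jm}-\kappa_j)$ and $\|\kappa_{j+1}-\kappa_j\|$ are $O(R^{-j\gamma})$. So $\kappa_j$ converges to some $\kappa_\infty\in\K$.

From now on we take $he^{-\kappa_\infty}$ as the reference metric, and write $\hat u=u-\int u\,\mu$. Using (\ref{lip}) and (\ref{ke}) at the intermediate levels, we have
\begin{equation}\label{C0}
\|\hat u_m\|=O(m^{-\gamma}).
\end{equation}

\subsection{Smooth convergence}

Fix $A\geq1$. We first construct approximate orbits by correcting the K\"ahler-Ricci flow (compare \cite{ta}). Given a smooth function $\psi$, put
\[
w_k=\sum_{i=0}^Am^{-i}\psi_i(k/m)\qquad(m\leq k\leq2m),
\]
where $\psi_0(1)=\psi$ and $\psi_i(1)=0$ for $i\geq1$. By (\ref{tyz}) and Taylor's formula, $w_k-S_kw_{k-1}=O(m^{-A-2})$ provided that, for $1\leq s\leq2$,
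\[
s\,\partial_s\psi_0=F_0(\psi_0),\qquad s\,\partial_s\psi_i=(\Delta_{\psi_0}+\lambda)\psi_i+R_i\quad(1\leq i\leq A).
\]
Here $R_i$ is a smooth differential expression in $s,\psi_0,\dots,\psi_{i-1}$.

By parabolic Schauder theory, these equations can be solved successively for $\psi$ in a small $C^{r_0}$-neighborhood $\mathcal U$ of $0$, where $r_0$ depends on $A$. On $\mathcal U$ the $\psi_i$ are uniformly bounded in $C^3(X)$, and $\omega_{\psi_0}\geq\omega/2$. They depend continuously on $\psi$ in the $C^\infty$ topology. In particular, if $\psi\to0$ in $C^\infty$ and $m\to\infty$, then $w_k\to0$ in $C^\infty$ and the error $O(m^{-A-2})$ is uniform.

By interior estimates, the functions $w_{2m}$ with $\psi\in\mathcal U$ and $m\geq1$ form a bounded subset of $C^\infty(X)$. So do the values $V(\log2)$ of the solutions of (\ref{heat}). Let $\mathcal B$ be a bounded subset of $C^\infty(X)$ which contains $0$ and all the functions $\hat w_{2m}+\ep\hat V(\log2)$ with $0\leq\ep\leq1$.

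\begin{lemma}\label{improve}
There is $\eta>0$ with the following property. If $m^{-A}\leq\ep\leq\eta$, $\psi\in\mathcal B$ and $\|\hat u_m-\psi\|\leq\ep$, then $\|\hat u_{2m}-\psi'\|\leq2^{-A}\ep$ for some $\psi'\in\mathcal B$. $\square$
\end{lemma}
{\em Proof}. Suppose there are counterexamples with $\ep\to0$. By (\ref{C0}), $\psi\to0$ uniformly. Since $\mathcal B$ is bounded, $\psi\to0$ in $C^\infty$. Apply Proposition \ref{linear} with $R=2$, $v_m=\hat u_m$ and the $w_k$ constructed from $\psi$. Along a subsequence,
\[
\hat u_{2m}=\hat w_{2m}+\ep\hat V(\log2)+o(\ep),
\]
which is a contradiction. $\square$\vspace{3mm}

Start with $\psi=0$, $\ep=\eta$ and a large $m$. Iteration shows that $\hat u_{2^jm}$ lies within $O(2^{-jA})$ of an element of $\mathcal B$. By (\ref{C0}), these elements tend to $0$ in $C^\infty$. Use the approximate orbits issuing from them, together with (\ref{lip}). For every large $k$ we obtain
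\[
u_{k-1}=w+v+\mbox{const},\qquad\|v\|=O(k^{-A}),
\]
where $w$ depends on $k$ and tends to $0$ in $C^\infty$.

Fix $r$ and take $A>2n+r+1$. Let $\{s_i\}$ be orthonormal for $\int|s|^2e^{-(k+\lambda)w}\mu$. The Gram matrix for $w+v$ is $I+O(k^{1-A})$ in operator norm. Hence
\[
e^{k(S_k(w+v)-S_kw)}=1+\frac{\sum_{i,j}a_{ij}\langle s_i,s_j\rangle e^{-kw}}{\sum_i|s_i|^2e^{-kw}},\qquad a_{ij}=O(k^{1-A}).
\]
By (\ref{tyz}), the denominator divided by $N_k$ tends to $1$ in $C^r$. Cauchy's estimates on balls of radius $1/k$ show that each $\langle s_i,s_j\rangle e^{-kw}$ is $O(k^{n+r})$ in $C^r$. So the fraction is $O(k^{2n+r+1-A})=o(1)$ in $C^r$. As $S_kw\to0$ in $C^r$, we conclude that $\hat u_k\to0$ in $C^r$.

This holds for every $r$. Interpolation with (\ref{C0}) gives $\|\hat u_k\|_{C^r}=O(k^{-\gamma})$ for all $r$ and all $\gamma<\min(2,\nu-\lambda)$. Finally, by (\ref{tyz}) and (\ref{ke}),
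\[
u_k-u_{k-1}=S_k\hat u_{k-1}-\hat u_{k-1}-\frac\lambda k\F(\hat u_{k-1})=O(k^{-1-\gamma}).
\]
So the means $\int u_k\,\mu$ converge with error $O(k^{-\gamma})$. The limit of $u_k$ is a constant, and the reference form is K\"ahler-Einstein. This proves (1). $\square$

\end{document}
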